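\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}

\newcommand{\bA}{\mathbf A}
\newcommand{\bC}{\mathbf C}
\newcommand{\bF}{\mathbf F}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\Qb}{\overline{\mathbf Q}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\End}{\operatorname{End}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Reductions of varieties of small height]{Hasse--Witt invariants of the
reductions of abelian and Calabi--Yau varieties of small height}
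\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

For a smooth projective variety $Y$ over a perfect field of characteristic
$p>0$, the stable rank of Frobenius on $H^{\dim Y}(Y,\cO_Y)$ is called the
\emph{Hasse--Witt invariant} of $Y$. If $X$ has trivial canonical bundle and is
defined over a number field, infinitely many of its reductions are expected to
have a nonzero Hasse--Witt invariant. This is a case of the weak ordinarity
conjecture of Musta\c{t}\u{a} and Srinivas \cite{MS}. For abelian varieties it
is the qualitative form of Serre's conjecture on ordinary primes.

The decomposition theorem \cite{Be} leaves three classes to consider:
irreducible symplectic varieties, abelian varieties and Calabi--Yau varieties.
Druel \cite{Dr} settled the question for the first class when the Picard number
is at least $2$ or $b_2$ is even, after Joshi--Rajan \cite{JR} and
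Bogomolov--Zarhin \cite{BZ} had treated K3 surfaces. For abelian varieties it is
settled in dimension at most $2$ (Serre, Ogus \cite{Og}; see also \cite{Saw})
and for certain small Mumford--Tate groups \cite{No,Pi,Fi,CLMPT}. It is open in
general; see \cite{CL} for a recent account.

These results use the fact that, at a non-ordinary prime, a suitably normalized
trace of Frobenius is a bounded integer. The argument fails for an abelian
threefold with endomorphism ring $\bZ$, and for a quintic threefold with large
Mumford--Tate group, where the integer has size $\sqrt p$. We treat such
varieties, in any dimension, when their height is small compared with the
logarithm of the degree of their field of moduli.

For a set $\Sigma$ of finite places of a number field $K$, put
\[
\delta_p(\Sigma)=\sum_{v\in\Sigma,\ v\mid p}\frac{[K_v:\bQ_p]}{[K:\bQ]}.
\]
The lower and upper \emph{mean densities} of $\Sigma$ are the lower and upper
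limits, as $P\to\infty$, of
$\frac1{\log P}\sum_{p\le P}\delta_p(\Sigma)\frac{\log p}{p}$. They do not
change when $\Sigma$ is pulled back to a finite extension of $K$.

\begin{theo}\label{th:ab}
For every $g\ge1$ there are constants $C$ and $C'$ with the following property.
Let $A$ be a principally polarized abelian variety of dimension $g$ over a
number field $K\subset\bC$. Assume that $\End(A_{\bC})=\bZ$, or that $A_{\bC}$
is simple and $g$ is prime. Let $r\ge2$ be the degree over $\bQ$ of its field of
moduli, let $h=\max(1,h_F(A))$ where $h_F$ is the stable Faltings height, and let
$E$ be the reflex field of its Mumford--Tate datum. Then the set of places of
ordinary reduction of $A$ has lower mean density at least
\[
\frac1{[E:\bQ]}-C\sqrt{\frac{h}{\log r}}.
\]
In particular, if $\log r\ge C'h$, then $A$ has infinitely many places of
ordinary reduction.
\end{theo}

We have $E=\bQ$ when the Mumford--Tate group is $\mathrm{GSp}_{2g}$. The
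criterion applies to each variety individually, and no subvariety of the moduli
space has to be removed.

\begin{coro}\label{cor}
Let $B$ be a real number. Up to isomorphism over $\Qb$, all but finitely many
principally polarized abelian threefolds with $h_F\le B$ have infinitely many
places of ordinary reduction. The same holds in each dimension for those with
endomorphism ring $\bZ$.
\end{coro}

We do not prove the conjecture itself. The theorem says nothing about varieties
over $\bQ$. Mean density counts places of all residue degrees, so we do not
obtain a positive Dirichlet density either. Remark~\ref{rem:gap} explains that,
for $\End=\bZ$, only the size of $C'$ separates the theorem from the qualitative
conjecture.

The proof does not use Galois representations. The conjugates of the moduli point
are Zariski dense, up to a large degree, in a subvariety $V$ of much smaller
degree. Through each conjugate we extend the Hodge line to a horizontal formal
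germ over $V$. Modulo $p$, the conjugate filtration gives a horizontal linear
form of degree $O(p)$, which vanishes on the germs at the non-ordinary
conjugates. An interpolation determinant on these germs is therefore divisible
by high powers of all the non-ordinary primes in a long interval, and we conclude
with the product formula.

The ingredients are classical. The conjugate filtration is used as by Katz
\cite{Ka70,Ka72}. Auxiliary constructions on formal leaves and their reductions
go back to the Chudnovskys, Andr\'e and Bost \cite{CC,An89,Bo}, and our zero
estimate is Shidlovsky's Wronskian argument. Interpolation determinants are due
to Laurent \cite{La}. Adding up their valuations over many primes is the idea of
Salberger's global determinant method \cite{Sal}, and of the height bound of
Bombieri and Zannier \cite{BoZ}.

\medskip

The same argument applies in higher weight. Let $\cX\to S$ be a smooth projective
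family, with a polarization and geometrically connected fibres of dimension $s$,
over a quasi-projective variety defined over a number field in $\bC$. Fix a
projective embedding of $S$ and an integer $1\le w\le s$. If $w$ is odd, assume
that the fibres have $b_{w-2}=0$. If $w$ is even, assume that $b_{w-2}=1$, and
that the primitive part of $H^w$ has dimension at least $5$ and a nonzero
component of type $(w/2,w/2)$. Let $G$ be the symplectic or special orthogonal
group of the primitive part. Ordinarity in degree $w$ is defined in
\S\ref{ss:ord}; it implies that Frobenius is bijective on $H^w(\cO)$.

\begin{theo}\label{th:cy}
Assume that the period map of $H^w$ is nonconstant on every curve in $S$. There
is a constant $C$ with the following property. Let $x\in S(\Qb)$ have degree
$r\ge2$ over $\bQ$ and logarithmic Weil height at most $h$, where $h\ge1$. Assume
that the Mumford--Tate group of $H^w(\cX_x)$ contains $G$, or else that $S$ is a
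smooth geometrically connected curve whose algebraic monodromy group contains
$G$. Then the reductions of $\cX_x$ are ordinary in degree $w$ on a set of places
of lower mean density at least $1-C\sqrt{h/\log r}$.
\end{theo}

For example, take a Lefschetz pencil over $\bQ$ of quintic threefolds or of plane
quartics. Its algebraic monodromy group is the symplectic group
\cite[5.10]{De74}. So there is $\varepsilon>0$ such that, for every large $q$ and
every integer $1\le m\le q^\varepsilon$, the fibre at $m\cdot2^{1/q}$ has
infinitely many ordinary reductions. For irreducible symplectic varieties and
$w=2$, the theorem complements \cite{Dr}, whose method concerns places of degree
one.

\section{Notation and reminders}

\subsection{Heights}
We take $\Qb\subset\bC$. For a place $v$ of a number field $K$, let $|\cdot|_v$
extend the usual absolute value of $\bQ$, and put
$\lambda_v=[K_v:\bQ_v]/[K:\bQ]$. If $v$ is finite, $\cO_v$ is its valuation ring
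and $\bF_v$ its residue field. For $x\in K^N$ put
$\|x\|_v=\max(1,|x_1|_v,\dots,|x_N|_v)$ and
$h(x)=\sum_v\lambda_v\log\|x\|_v$. The height of a polynomial is the projective
height of its coefficients. \emph{Almost all} means all but finitely many.

\subsection{Ordinarity}\label{ss:ord}
Let $Y$ be smooth and projective over a perfect field of characteristic $p$, with
degenerate Hodge spectral sequence. The space $H=H^w_{\mathrm{dR}}(Y)$ carries
the decreasing Hodge filtration $F^\bullet$ and the increasing conjugate
filtration $D_\bullet$, where $D_j$ is the image of
$H^w(Y,\tau_{\le j}\Omega_Y^\bullet)$. The Cartier isomorphism identifies
$\mathrm{gr}^D_j$ with the Frobenius twist of $\mathrm{gr}_F^j$. We say that $Y$
is \emph{ordinary in degree $w$} if the two filtrations are opposite, that is, if
$H=F^i\oplus D_{i-1}$ for all $i$. For $i=1$ this says that Frobenius is
bijective on $H^w(Y,\cO_Y)$. For an abelian variety and $w=1$ it is the usual
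notion.

\subsection{Prepared families}\label{ss:prep}
Let $S$ be a smooth integral $\bQ$-variety of dimension $d\ge1$, and let
$\cX\to S$ be smooth and projective. Put $H=H^w_{\mathrm{dR}}(\cX/S)$ and
\[
M=\bigotimes_{i=1}^{w}\ \bigwedge\nolimits^{\operatorname{rk}F^i}H,
\qquad
\cL=\bigotimes_{i=1}^w\det F^i\subset M .
\]
The bundle $M$ carries the Gauss--Manin connection $\nabla$, and the line bundle
$\cL$ is the last nonzero step of its Hodge filtration. We call the family
\emph{prepared} if
\begin{itemize}
\item $S$ is closed in $\bA^N$, with coordinates $t_1,\dots,t_N$, and
$(t_1,\dots,t_d)\colon S\to\bA^d$ is \'etale;
\item $M$ has a basis whose first element $\omega$ generates $\cL$.
\end{itemize}
Let $Y_1,\dots,Y_\rho$ be the dual basis. By noetherian induction, the base of
any smooth projective family over $\bQ$ is a finite disjoint union of closed
points and of subvarieties over which the family is prepared. The height in each
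of their affine embeddings is $O(h+1)$, where $h$ is a height given by a
projective embedding of the original base.

We spread a prepared family out to a smooth scheme $\cS$ over $\bZ[1/N_0]$. We
arrange that the conditions above persist, that all Hodge and de Rham sheaves are
locally free, that the Hodge spectral sequence degenerates, and that the ideal of
$\cS$ has a monic Gr\"obner basis for an order refining the degree. A function on
$\cS$ which has degree at most $j$ over $\bQ$ then has a representative of degree
at most $j$ over $\bZ[1/N_0]$.

In Sections \ref{s:p} to \ref{s:nf} a prepared family is fixed. The letter $C$
denotes positive constants which depend only on it.

\section{Some preliminaries}

\begin{lemm}\label{le:hodge}
Let $\mathcal M$ be a polarizable variation of Hodge structure on a smooth
connected complex algebraic variety. If the last nonzero step of its Hodge
filtration has rank one, it is contained in an irreducible flat subbundle.
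\end{lemm}

\begin{proof}
By \cite[Proposition 1.13]{De87}, $\mathcal M=\bigoplus\mathcal M_i\otimes W_i$
as complex variations, where the $\mathcal M_i$ are irreducible local systems and
the $W_i$ are constant. The last step has rank one, so it lies in one summand. It
is the tensor product of the last step of $\mathcal M_i$ and of a line
$W_i'\subset W_i$. Take $\mathcal M_i\otimes W_i'$.
\end{proof}

\begin{lemm}\label{le:count}
Consider a set of monomials in $t_1,\dots,t_N,Y_1,\dots,Y_\rho$ which is closed
under taking divisors. Let $\cN(n,b)$ be the number of its elements of degree at
most $n$ in $t$ and exactly $b$ in $Y$. For $0\le j<n$ and $0\le m<b$,
\[
\cN(n-j,b-m)\ge\Bigl(1-\frac{Nj}{n}-\frac{\rho m}{b}\Bigr)\cN(n,b).
\]
\end{lemm}

\begin{proof}
Count the pairs $(Q,Q/Y_i)$, each with weight the exponent of $Y_i$ in $Q$. This
gives $b\,\cN(n,b)\le(b-1+\rho)\,\cN(n,b-1)$. After homogenizing in $t$, the same
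count gives $n\,\cN(n,b)\le(n+N)\,\cN(n-1,b)$. By iteration,
$\cN(n-j,b-m)\ge(1-j/n)^N(1-m/b)^{\rho-1}\cN(n,b)$.
\end{proof}

\begin{lemm}\label{le:wald}
Let $V\subset\bC^N$ be an irreducible variety of dimension $e\ge1$. Let
$Z\subset V$ be a finite set at whose points $\pi=(t_1,\dots,t_e)$ is \'etale.
Suppose that a polynomial function $W\ne0$ on $V$, of degree at most $m$,
vanishes to order at least $\mu\ge1$ on $Z$. Then some nonzero polynomial in
$t_1,\dots,t_e$ of degree at most $e\,2^e(\deg V)\,m/\mu$ vanishes on $\pi(Z)$.
\end{lemm}

\begin{proof}
Put $q=2^e\deg V$. The functions of degree at most $2qm$ on $V$ form a space of
dimension at most $(\deg V)\binom{2qm+e}{e}\le q\binom{qm+e}{e}$, by \cite{Ch}.
So there is a nontrivial relation $\sum_{i=0}^qP_i(t_1,\dots,t_e)W^i=0$ with
$\deg P_i\le qm$. Dividing by a power of $W$, we may assume that $P_0\ne0$. Then
$P_0$ vanishes to order at least $\mu$ on $\pi(Z)$. The theorem of Waldschmidt
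and Skoda \cite{Wa,Sk} says that a nonzero polynomial of degree at most
$e\deg P_0/\mu$ then vanishes on $\pi(Z)$.
\end{proof}

\section{In characteristic $p$}\label{s:p}

\begin{lemm}\label{le:ell}
After enlarging $N_0$, there is an integer $\kappa\ge1$ with the following
property. For each $p\nmid N_0$ there is a linear form
$\ell_p=\sum_a\ell_{p,a}Y_a$, with $\ell_{p,a}\in\bF_p[t_1,\dots,t_N]$ of degree
at most $\kappa p$, such that on $\cS\otimes\bF_p$:
\begin{enumerate}
\item $\nabla\ell_p=0$;
\item $\ell_p$ is the projection $M\to\bigotimes_i\det(H/D_{i-1})$, followed by a
trivialization of the target.
\end{enumerate}
In particular, a fibre is ordinary in degree $w$ exactly when $\ell_p(\omega)$
does not vanish at the corresponding point.
\end{lemm}

\begin{proof}
The relative conjugate filtration is horizontal and commutes with base change.
The Cartier isomorphism identifies $\mathrm{gr}_j^D$ with
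$F_{\mathrm{abs}}^*\mathrm{gr}_F^j$, endowed with its canonical connection
(\cite[\S5]{Ka70}, \cite[\S2.3]{Ka72}). Hence the target in (2) is
$F_{\mathrm{abs}}^*\cL=\cL^{\otimes p}$, and $\omega^{\otimes p}$ is a horizontal
generator of it. This defines $\ell_p$, and it remains to bound its degree.

Let $\bar S$ be the normalization of the projective closure of $S$, and let
$\Delta$ be a prime divisor at infinity. Apply semistable reduction \cite{KKMS}
at the generic point of $\Delta$. We get a generically finite map $S'\to\bar S$,
with $S'$ smooth, and a smooth divisor $\Delta'\subset S'$ dominating $\Delta$,
such that the pulled-back family has a projective semistable model over
$(S',\Delta')$. Shrink $S'$ around the generic point of $\Delta'$ and spread out.
We may then assume that the logarithmic Hodge and de Rham sheaves are locally
free and that the Hodge spectral sequence degenerates.

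The Cartier isomorphism holds for semistable families \cite[\S1]{Il}. So the
terms $E_2$ of the logarithmic conjugate spectral sequence are the Frobenius
pullbacks of the Hodge sheaves. They are torsion free, and the differentials
vanish because they do so away from $\Delta'$. Thus $M\to\cL^{\otimes p}$ extends
to a morphism between the logarithmic extensions of these bundles. The orders
along $\Delta'$ of our basis of $M$, and of the generator $\omega$ of $\cL$, are
the same for almost all $p$. It follows that $\ell_{p,a}$ has poles of order at
most $Cp$ along $\Delta$ modulo $p$.

For almost all $p$ the reduction of $\bar S$ is normal, so $\ell_{p,a}$ is a
section of $\cO(Cp)$ on it. The ring $\bigoplus_jH^0(\bar S,\cO(j))$ is finitely
generated, and its formation commutes with reduction modulo almost all primes.
Its generators are polynomial functions on $S$. This gives $\kappa$.
\end{proof}

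Let $x\in S(K)$, and put $h=\max(1,h(x))$ and $z_i=t_i-x_i$ for $i\le d$. Let
$t_j(z)\in K[[z_1,\dots,z_d]]$ be the expansion of $t_j$ at $x$. Let
$y(z)=(y_1(z),\dots,y_\rho(z))$ be the horizontal formal section of $M$ with
$y(0)=\omega(x)$. The next lemma is the standard fact that the $y_a$ are
$G$-functions (compare \cite{An89}), made uniform in $x$.

\begin{lemm}\label{le:G}
Let $T\ge1$. There are numbers $B_v\ge1$ and $Q_v\ge1$, with $Q_v=1$ at the
infinite places, such that
\[
\sum_v\lambda_v\log B_v\le Ch,\qquad\sum_v\lambda_v\log Q_v\le CT,
\]
and the following holds. For $1\le|\alpha|\le T$, the coefficients of $z^\alpha$
in $t_j(z)$ and in $y_a(z)$ have $v$-adic absolute value at most
$B_v^{|\alpha|}$ and $Q_vB_v^{|\alpha|}$ respectively. If $v\mid p$ with $p>T$
and $p\nmid N_0$, and $x$ is integral at $v$, then $B_v=Q_v=1$.
\end{lemm}

\begin{proof}
These coefficients are the values at $x$ of $\partial^\alpha t_j/\alpha!$ and of
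$(\nabla^\alpha Y_a)(\omega)/\alpha!$. By induction on $|\alpha|$, the numerators
are represented by polynomials of degree at most $C|\alpha|$. The sum of the
absolute values of their coefficients is at most $C^{|\alpha|}|\alpha|!$, and
their Gauss norms at the primes dividing $N_0$ are at most $C^{|\alpha|}$. We
have $|\alpha|!/\alpha!\le d^{|\alpha|}$ and $|\alpha!|_p\ge2^{-|\alpha|}$. So we
can take $B_v=C\|x\|_v^C$ and $Q_v=1$ for $v\mid N_0\infty$.

Let $p\nmid N_0$. The functions $\partial^\alpha t_j/\alpha!$ are $p$-integral
because $\cS\to\bA^d$ is \'etale. Let $\mathbf k$ be the perfection of the
function field of a component of $\cS\otimes\bF_p$. Lift the generic point to a
point of $\cS$ over the Witt ring $W(\mathbf k)$. On its formal neighbourhood
$W(\mathbf k)[[z]]$, with the Frobenius lift $z_i\mapsto z_i^p$, the bundle $M$
is an $F$-crystal. Its Frobenius matrix $\Phi(z)$ is integral. By Poincar\'e
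duality, $p^{w'}\Phi(0)^{-1}$ is integral for some $w'$ independent of $p$. The
fundamental solution $U$ with $U(0)=1$ satisfies
\[
U(z)=\Phi(z)\,U^\sigma(z^p)\,\Phi(0)^{-1},
\]
where $\sigma$ is the Frobenius of $W(\mathbf k)$. Its coefficients of degree
less than $p$ are integral. By induction, those of degree less than $p^{i+1}$
have denominator dividing $p^{w'i}$. Hence
$\operatorname{lcm}(1,\dots,T)^{w'}(\nabla^\alpha Y_a)(\omega)/\alpha!$ is
$p$-integral on $\cS$ for $|\alpha|\le T$. By the last property in
\S\ref{ss:prep}, we can take $B_v=\|x\|_v^C$ and
$Q_v=|\operatorname{lcm}(1,\dots,T)|_v^{-w'}$ for $v\mid p$.
\end{proof}

\section{The method of Siegel and Shidlovsky}\label{s:zero}

Fix $x\in S(\Qb)$ of degree $r$ over $\bQ$. Put $h=\max(1,h(x))$, and let $K$ be
a finite Galois extension of $\bQ$ containing $\bQ(x)$.

\subsection{A subvariety through the conjugates}

\begin{lemm}\label{le:V}
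Let $a\ge1$ be an integer, and suppose that $r$ is large in terms of $a$ and $S$.
After renumbering $t_1,\dots,t_d$, there are integers $1\le e\le d$ and $k\ge2$,
with $\log k\ge\log r/(2da^d)$, such that:
\begin{enumerate}
\item no nonzero polynomial in $\bQ[t_1,\dots,t_e]$ of degree at most $k^a$
vanishes at $x$;
\item for $e<j\le d$ there is $P_j\in\bQ[t_1,\dots,t_e,t_j]$, of degree at most
$k$ and height at most $k^Ch$, with $P_j(x)=0$ and
$(\partial P_j/\partial t_j)(x)\ne0$.
\end{enumerate}
The constant $C$ does not depend on $a$.
\end{lemm}

\begin{proof}
Put $k_{d+1}=\lceil r^{1/(2da^d)}\rceil$, and $k_j=k_{j+1}^a$ for $j\le d$. Call
a set of $j$ coordinates among $t_1,\dots,t_d$ \emph{free} if their values at $x$
satisfy no nonzero rational polynomial of degree at most $k_j$. If no single
coordinate were free, we would have $r\le Ck_1^d$, which is false for large $r$.
Take a free set of maximal cardinality $e$, number it $t_1,\dots,t_e$, and put
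$k=k_{e+1}$. This gives (1).

For $e<j\le d$, some nonzero polynomial in $\bQ[t_1,\dots,t_e,t_j]$ of degree at
most $k$ vanishes at $x$. Choose one, $P_j$, of least degree, and among these one
with fewest monomials. It involves $t_j$ by (1). So $\partial P_j/\partial t_j$
is nonzero and of smaller degree, and it does not vanish at $x$.

Form the matrix of the values of the monomials of $P_j$ at the conjugates of $x$.
Its kernel is defined over $\bQ$, and by minimality it is spanned by the
coefficient vector of $P_j$. By Cramer's rule, this vector is proportional to a
vector of minors on fewer than $q=(k+1)^d$ rows. Its height is therefore at most
$qkh+\log q!\le k^Ch$.
\end{proof}

The integer $a$ will be chosen in Proposition~\ref{pr:zero}. The locus defined by
the $P_j$ in $S$ is \'etale over $\bA^e$ at $x$. Let $V$ be its unique geometric
component through $x$, and let $L\subset\bQ(x)$ be the field of definition of
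$V$. By B\'ezout's theorem,
\begin{equation}\label{eq:bez}
[L:\bQ]\deg V\le Ck^d .
\end{equation}
Let $V^\circ\subset V$ be the open set where
$J=\prod_j\partial P_j/\partial t_j$ does not vanish. It is smooth, geometrically
connected and \'etale over $\bA^e$. It contains the set $Z=\Gal(K/L)\cdot x$.

For $x'\in V^\circ$ and a polynomial $Q(t,Y)$, form $Q(t(z),y(z))$ at $x'$ and
restrict it to $V^\circ$. We write $Q_{x'}$ for the resulting power series in
$z_1,\dots,z_e$.

\begin{lemm}\label{le:size}
There is an integer $c\ge1$, depending only on the family, with the following
property. Let $n\ge k^c$, let $T=\lfloor n/k^c\rfloor$, and let $x'\in Z$. There
are numbers $U_v\ge1$ with $\sum_v\lambda_v\log U_v\le Cnh$ such that, for every
monomial $Q$ of degree at most $n$ in $t$ and $k$ in $Y$, the coefficients of
degree at most $T$ of $Q_{x'}$ have $v$-adic absolute value at most $U_v$.
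\end{lemm}

\begin{proof}
By conjugation we may take $x'=x$. On $V$, the coordinate $z_j$ with $j>e$ is the
solution without constant term of an equation $z_j=\Gamma(z_1,\dots,z_e,z_j)$.
Here $\Gamma$ is obtained by expanding $P_j$ at $x$ and dividing by
$-(\partial P_j/\partial t_j)(x)$. It has no constant term and no term $z_j$, and
its coefficients have affine height at most $k^Ch$.

By induction, the coefficient of $z^\alpha$ in $z_j$ is a polynomial of degree at
most $2|\alpha|-1$ in the coefficients of $\Gamma$, with nonnegative integer
coefficients. If every possible coefficient of $\Gamma$ is set equal to $1$, this
polynomial takes a value at most $C^{|\alpha|}$, by the analytic implicit
function theorem. So the coefficient is at most $(B'_v)^{|\alpha|}$ at $v$, for
numbers $B'_v\ge1$, almost all equal to $1$, with
$\sum\lambda_v\log B'_v\le k^Ch$.

Let $B_v$ and $Q_v$ be as in Lemma~\ref{le:G}. Put $\tau_v=(B_vB'_v)^{-1}$ at
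the finite places, and $\tau_v=(CB_vB'_v)^{-1}$ with $C$ large at the infinite
places. On series in $z_1,\dots,z_e$ truncated in degree $T$, use the maximum
norm (for finite $v$) or the sum norm (for infinite $v$) with weights
$\tau_v^{|\alpha|}$. These norms are submultiplicative. By Lemma~\ref{le:G}, the
series $t_j$ and $y_a$ have norm at most $\|x\|_v$ and $Q_v$ respectively, up to
a factor $2$ at infinity. We can thus take $U_v=\tau_v^{-T}\|x\|_v^nQ_v^k$,
multiplied by $2^{n+k}$ at infinity. Then
\[
\sum_v\lambda_v\log U_v\le k^CTh+nh+CkT+(n+k)\log2,
\]
and it suffices to take $c$ at least equal to the exponent of $k$ in the first
term.
\end{proof}

\subsection{The ring of the horizontal germs}
For $b\ge0$, let $M_b\subset\operatorname{Sym}^bM|_{V^\circ}$ be the submodule
generated by $\omega^b$ and its covariant derivatives. It is a subbundle with
connection, defined over $L$. By Lemma~\ref{le:hodge}, it is irreducible over
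$\bC$.

A polynomial $Q(t,Y)$ which is homogeneous of degree $b$ in $Y$ defines a section
of $M_b^\vee$. For any $x'\in V^\circ(\bC)$, the germ $y(z)^b$ is a nonzero
horizontal formal section of $M_b$. The sections of $M_b^\vee$ which kill it form
a proper submodule stable under $\nabla$, and this submodule is zero. Therefore
\begin{equation}\label{eq:ker}
Q_{x'}=0\iff Q\text{ vanishes on }M_b .
\end{equation}
Let $R=\bigoplus_bR_b$ be the quotient of $L[t,Y]$ by the $Y$-homogeneous ideal
which these equivalent conditions define. By \eqref{eq:ker}, $R\otimes_L\bC$
embeds in a polynomial ring in one variable over $\bC[[z]]$. So $R$ is
geometrically integral.

Choose a monomial order which compares degrees in $t$ first, and a monic
Gr\"obner basis of this ideal. Let $R(n,b)$ be the span of the standard monomials
of degree at most $n$ in $t$ and $b$ in $Y$, and let $\cN(n,b)$ be its dimension.
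For almost all places $v$ of $K$, the Gr\"obner basis is $v$-integral and defines
an $\cO_v$-algebra $R_v$ with the following properties:
\begin{itemize}
\item the standard monomials form a basis of $R_v$;
\item the corresponding lattices satisfy
$R(n,b)_v\,R(n',b')_v\subset R(n+n',b+b')_v$;
\item $R_v\otimes\bF_v$ is a domain, since geometric integrality spreads out.
\end{itemize}
The excluded places depend on $x$, but not on $n$.

\begin{prop}\label{pr:zero}
The integer $a$ can be chosen, depending only on the family, so that the
following holds. For all $n$ large in terms of $x$, and
$T=\lfloor n/k^c\rfloor$, the map
\[
R(n,k)\otimes_LK\longrightarrow\bigoplus_{x'\in Z}K[z_1,\dots,z_e]/(z)^{T+1},
\qquad Q\longmapsto(Q_{x'}),
\]
is injective.
\end{prop}

\begin{proof}
Let $Q\ne0$ be in the kernel, and view it as a section of $M_k^\vee$. This bundle
has rank $\nu\le(k+1)^\rho$. Consider the spans, over the function field of $V$,
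of the $\nabla^\alpha Q$ with $|\alpha|\le i$, the derivatives being taken in
$t_1,\dots,t_e$. They increase strictly with $i$ until they are stable under
$\nabla$. By irreducibility, there are $\alpha_1,\dots,\alpha_\nu$ of length less
than $\nu$ such that the $\nabla^{\alpha_i}Q$ form a basis at the generic point.

Fix, independently of $n$, sections $u_1,\dots,u_\nu$ of $M_k$ which have
polynomial coordinates and form a basis at the generic point. Multiply
$\det\langle\nabla^{\alpha_i}Q,u_j\rangle$ by a fixed power of $J$. We get a
nonzero polynomial function $W$ on $V$ of degree at most $\nu n+O(1)$, where
$O(1)$ is independent of $n$.

At $x'\in Z$, take a horizontal formal frame of $M_k$ whose first vector is
$y(z)^k$. The series
$\langle\nabla^{\alpha_i}Q,y^k\rangle=\partial^{\alpha_i}Q_{x'}$ all vanish to
order at least $T-\nu$, and hence so does $W$. For large $n$ we have
$(\nu n+O(1))/(T-\nu)\le2\nu k^c$. Lemma~\ref{le:wald} gives a nonzero polynomial
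in $t_1,\dots,t_e$, of degree at most $C(\deg V)\nu k^c$, which vanishes on $Z$.
Since $Z$ is stable under $\Gal(K/L)$, we may take it with coefficients in $L$.
By \eqref{eq:bez}, its norm to $\bQ$ has degree at most $Ck^{d+c}(k+1)^\rho$.
Choose $a$ so that this is at most $k^a$ for all $k\ge2$. We then contradict
Lemma~\ref{le:V}\,(1).
\end{proof}

\section{Over a number field}\label{s:nf}

We keep the notation of Section~\ref{s:zero}, with $a$ as in
Proposition~\ref{pr:zero}. The fibre $M_1(x)$ is a $K$-subspace of $M(x)$. It
contains $\omega(x)$, and it is stable under the monodromy of $V^\circ(\bC)$. It
has a well-defined reduction at almost all places. We call such a place $v\mid p$
\emph{admissible} if $\ell_p$ does not vanish on the reduction of $M_1(x)$.

\begin{theo}\label{th:main}
Suppose that $r\ge C$. Let $\Sigma$ be the set of admissible places at which the
reduction of $\cX_x$ is not ordinary in degree $w$. Then $\Sigma$ has upper mean
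density at most $C\sqrt{h/\log r}$.
\end{theo}

\begin{proof}
Write $\delta_p=\delta_p(\Sigma)$. Let $n$ be large in terms of $x$ and $K$, and
put $T=\lfloor n/k^c\rfloor$ and $\cN=\cN(n,k)$. Write the map of
Proposition~\ref{pr:zero} in the monomial bases, and choose a nonzero minor
$\Delta\in K$ of size $\cN$. Each of its rows is a Taylor coefficient at some
point of $Z$.

\smallskip
\emph{Divisibility.} Let $v\mid p$ with $n/k<p\le n$. Then $p>T$. As $n$ is
large, $v$ is unramified and lies outside the finite sets excluded so far. In
particular, the truncated expansions of all elements of $R_v$ at the points of
$Z$ are $v$-integral.

Call a row at $\sigma x$, with $\sigma\in\Gal(K/L)$, \emph{special at $v$} if
$\sigma^{-1}v\in\Sigma$. This means that modulo $v$ the form $\ell_p$ vanishes on
$\omega(\sigma x)$ but not on $M_1(\sigma x)$. Let $\beta_v$ be the proportion of
special rows in $\Delta$. Each row is special on a set of places above $p$ of
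total weight $\delta_p$, so
\begin{equation}\label{eq:beta}
\sum_{v\mid p}\lambda_v\beta_v=\delta_p,\qquad
\sum_{v\mid p}\lambda_v\beta_v^2\ge\delta_p^2 .
\end{equation}
Put $\gamma=1/(2\kappa N+2\rho)$ and $m=\lfloor\gamma\beta_vn/p\rfloor$. We claim
that
\begin{equation}\label{eq:div}
-\log|\Delta|_v\ge\tfrac12\,\beta_v\,\cN\,m\log p .
\end{equation}

We may assume that $m>0$, so that some row is special. Lift $\ell_p$ to a linear
form $\tilde\ell\in\bZ[t,Y]$ of degree at most $\kappa p$ in $t$. The linear
forms in the ideal defining $R$ vanish on every $M_1(\sigma x)$. Since some row
is special, the image of $\tilde\ell$ in the domain $R_v\otimes\bF_v$ is
therefore nonzero. Hence
\[
\tilde\ell^{\,m}\,R(n-\kappa mp,\,k-m)_v
\]
is a direct summand of $R(n,k)_v$, of rank $\cN(n-\kappa mp,k-m)$. We have
$mp/n\le\gamma\beta_v$ and $m/k\le\gamma\beta_v$. By Lemma~\ref{le:count}, the
rank is at least $(1-\beta_v/2)\cN$.

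Let $x'$ carry a special row. In the $d$ coordinates of $S$, the coefficient of
$z^\alpha$ in $\tilde\ell(t(z),y(z))$ is
$(\nabla^\alpha\tilde\ell)(\omega)(x')/\alpha!$. For $\alpha=0$ it is divisible
by $p$ because the row is special. For $0<|\alpha|\le T$ it is divisible by $p$
because $\nabla\ell_p=0$ and $T<p$. This remains true after restriction to $V$.
So on the summand above, all special rows are divisible by $p^m$.

Now compute $\Delta$ in a basis of $R(n,k)_v$ adapted to the summand, which
changes it by a unit. There are $\beta_v\cN$ special rows, and at most
$\beta_v\cN/2$ columns lie outside the summand. Every term of the determinant
thus contains at least $\beta_v\cN/2$ entries divisible by $p^m$. This proves
\eqref{eq:div}.

\smallskip
\emph{The product formula.} Use $m\ge\gamma\beta_vn/p-1$, \eqref{eq:beta},
\eqref{eq:div} and $\sum_{p\le n}\log p\le2n$. We obtain
\[
-\sum_{n/k<p\le n}\ \sum_{v\mid p}\lambda_v\log|\Delta|_v
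\ \ge\ \frac{\gamma\,\cN n}{2}\sum_{n/k<p\le n}\delta_p^2\,\frac{\log p}{p}
-\cN n .
\]
By Lemma~\ref{le:size}, the sum of $\lambda_v\log|\Delta|_v$ over all the other
places is at most $\cN(\log\cN+Cnh)$, and $\log\cN\le n$ for large $n$. The
product formula gives
\[
\sum_{n/k<p\le n}\delta_p^2\,\frac{\log p}{p}\le Ch
\qquad\text{for all large }n .
\]
Take $n=k^j$ and sum over $j$:
\[
\sum_{p\le P}\delta_p^2\,\frac{\log p}{p}\le Ch\,\frac{\log P}{\log k}+O(1).
\]
We have $\sum_{p\le P}(\log p)/p\sim\log P$, and $\log r\le C\log k$ by
Lemma~\ref{le:V}. The theorem follows from the Cauchy--Schwarz inequality.
\end{proof}

\section{Proof of Theorems \ref{th:ab} and \ref{th:cy}}

It remains to find admissible places. We first give a general criterion.

\begin{prop}\label{pr:adm}
Let $\mathcal G\subset\mathrm{GL}(H(x))$ be an algebraic group over $K$. Suppose
that the orbit of the Hodge filtration under $\mathcal G(\bC)$ is contained in
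its orbit under the algebraic monodromy group of $V^\circ$. Let $v$ be a place at
which some element of $\mathcal G(\overline{\bF}_v)$ carries $F^\bullet$ to a
filtration opposite to $D_\bullet$. Then, with finitely many exceptions, $v$ is
admissible.
\end{prop}

\begin{proof}
The orbit map $u\mapsto u\,\omega(x)$ sends $\mathcal G$ into $M_1(x)$. The same
is therefore true modulo almost all $v$. If $uF^\bullet$ is opposite to
$D_\bullet$, then $\ell_p(u\,\omega(x))\ne0$ by Lemma~\ref{le:ell}\,(2).
\end{proof}

We use two facts about a polarizable integral variation of Hodge structure on a
smooth connected variety. Its connected algebraic monodromy group is a normal
$\bQ$-subgroup of the derived group of the generic Mumford--Tate group
\cite[Theorem 1]{An92}. If this subgroup is trivial, the period map is constant,
by the theorem of the fixed part.

In both proofs we regard the base as a variety over $\bQ$ and stratify it as in
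\S\ref{ss:prep}. Points of bounded degree can be ignored, since the asserted
bounds are trivial for them when $C$ is large. So we may apply
Theorem~\ref{th:main} on the stratum containing $x$.

\begin{proof}[Proof of Theorem \ref{th:cy}]
The algebraic monodromy group of $V^\circ$ contains $G$. If $S$ is a curve, this
holds because $V^\circ$ is open in it. In the other case, the generic
Mumford--Tate group on $V^\circ$ contains the Mumford--Tate group at $x$, so its
derived group is $G$. This group is almost simple, and the period map is
nonconstant on $V^\circ$, so the two facts above apply.

Let $\eta$ be the class of the polarization. For almost all $v$, the pairing
$(\xi,\xi')=\int\xi\,\xi'\,\eta^{s-w}$ is nondegenerate on the de Rham cohomology
of the reduction. The filtrations $F^\bullet$ and $D_\bullet$ are multiplicative,
$\eta$ lies in $F^1\cap D_1$, and $F^{s+1}=D_{s-1}=0$ in degree $2s$. Comparing
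dimensions, we get
\[
(F^i)^\perp=F^{w+1-i},\qquad(D_{i-1})^\perp=D_{w-i}.
\]
If $w$ is even, $\eta^{w/2}$ is a non-isotropic vector of $F^{w/2}\cap D_{w/2}$,
and we pass to its orthogonal complement.

There is a self-dual filtration opposite to $D_\bullet$, and its steps have the
same dimensions as those of $F^\bullet$. By Witt's theorem, an isometry over
$\overline{\bF}_v$ carries $F^\bullet$ to it. For even $w$ we can take this
isometry of determinant $1$, because the middle graded piece of the primitive
part is nonzero. Proposition~\ref{pr:adm} shows that almost all places are
admissible, and Theorem~\ref{th:main} concludes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:ab}]
Take $w=1$ and the universal family over the moduli space of principally
polarized abelian varieties with level $3$ structure. Let $x$ be a point
representing $A$. Its degree is at least $r$, and its Weil height is $O(h)$ by
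Faltings's comparison of heights \cite[\S3]{Fa}. We may enlarge $K$ freely.

Let $G_A$ be the Mumford--Tate group of $A$, and let $G_V\supset G_A$ be the
generic one on $V^\circ$. The period map is nonconstant on $V^\circ$, so the
connected monodromy group is a nontrivial normal $\bQ$-subgroup of
$G_V^{\mathrm{der}}$. We claim that $G_V^{\mathrm{der}}$ is almost $\bQ$-simple.

If $\End(A_\bC)=\bZ$, then $G_V$ acts absolutely irreducibly on $H^1$. Over
$\bC$, this representation is a tensor product indexed by the simple factors of
$G_V^{\mathrm{der}}$. The Hodge cocharacter has only two weights, so it is
noncentral on exactly one factor. Its conjugates under $G_V(\bC)$ and
$\operatorname{Aut}(\bC)$ generate $G_V$. Hence the Galois group permutes the
factors transitively. If $A_\bC$ is simple and $g$ is prime, the very general
fibre over $V^\circ$ is simple of prime dimension. By Tankeev's theorem
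\cite{Ri}, its Hodge group is the centralizer of its endomorphisms in the
symplectic group. This centralizer is either a torus or has almost $\bQ$-simple
derived group. The claim follows.

The connected monodromy group is therefore $G_V^{\mathrm{der}}$, and it contains
$G_A^{\mathrm{der}}$. The centre of $G_A$ preserves the Hodge filtration. So the
hypothesis of Proposition~\ref{pr:adm} holds for the stabilizer $\mathcal G$ of
the de Rham components of a finite set of Hodge tensors defining $G_A$. By
\cite{De82}, these components are defined over $K$ once $K$ is large enough. We
also assume that $E\subset K$.

We now use the following result of Kisin \cite{Ki} and Zhang
\cite[Theorem 2.4.1]{Zh}, for the Shimura variety of $G_A$. For almost all $v$,
the de Rham cohomology of the reduction of $A$, with its tensors, is a $G_A$-zip
of type $\mu$. Here $\mu$ is a Hodge cocharacter defined over the residue field
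of $E$ at $v$. In particular, over $\overline{\bF}_v$ one trivialization
respecting the tensors carries $F^\bullet$ to the decreasing filtration defined
by $\mu$. Another carries $D_\bullet$ to the increasing filtration defined by the
Frobenius twist $\mu^{(p)}$.

If $v$ induces a place of degree one of $E$, then $\mu^{(p)}=\mu$. The two
trivializations then differ by an element of $\mathcal G(\overline{\bF}_v)$ which
carries $F^\bullet$ to a filtration opposite to $D_\bullet$. So almost all such
$v$ are admissible. By the prime ideal theorem for $E$, they have mean density
$1/[E:\bQ]$. Theorem~\ref{th:main} now gives the stated lower bound.

Finally, the Galois action on conjugacy classes of cocharacters of $G_A$ factors
through a finite subgroup of $\mathrm{GL}_{g+1}(\bZ)$. So $[E:\bQ]$ is bounded in
terms of $g$, which gives the last assertion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
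A non-simple abelian threefold is isogenous to a product of abelian varieties of
dimension at most $2$. Over a suitable number field, each factor is ordinary on a
set of places of Dirichlet density one \cite{Og,Saw}, and hence so is the
product. In the other cases, Theorem~\ref{th:ab} applies unless $r$ is bounded in
terms of $g$ and $B$. There are only finitely many principally polarized abelian
varieties of given dimension with bounded height and field of moduli of bounded
degree \cite{Fa}.
\end{proof}

\begin{rema}\label{rem:gap}
Let $A$ be any principally polarized abelian variety over a number field with
$\End(A_\bC)=\bZ$. For a prime $q$, let $A_q$ be its quotient by a maximal
isotropic subgroup of $A[q]$. Then $A_q$ is principally polarized, it is ordinary
at the same places as $A$, and $h_F(A_q)\le h_F(A)+\frac g2\log q$. Every isogeny
from $A$ to $A_q$ has degree at least $q^g$. By the isogeny estimates of Masser
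and W\"ustholz, in the form of \cite{GR}, the field of moduli of $A_q$ has degree
at least $q^{c(g)}$ for large $q$, with $c(g)>0$. So every such isogeny class
contains members with $\log r\ge(c(g)/g)\,h$. If Theorem~\ref{th:ab} held with
$C'\le c(g)/g$, all these abelian varieties would have infinitely many ordinary
places. Our proof does not give so small a constant.
\end{rema}

\end{document}
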